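\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Quantitative metric SYZ conjecture and heat kernel entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\maketitle

\begin{abstract}
For any polarised maximal degeneration of Calabi-Yau manifolds, we construct special Lagrangian torus fibrations on all but a fraction $|\log|t||^{-2+o(1)}$ of the volume of $X_t$. In general the exponent $2$ cannot be increased if the metric is to be almost flat at the scale of the fibres.
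\end{abstract}

\section{Introduction}

We ask how much of a Calabi-Yau (CY) manifold near a large complex structure limit is filled by special Lagrangian tori. The qualitative answer is the metric form of the Strominger-Yau-Zaslow (SYZ) conjecture \cite{SYZ}, which is now a theorem. Our setting is that of Li \cite{Li23}.

\begin{itemize}
\item $X\to S\setminus\{0\}$ is a smooth projective family of connected $n$-folds over a punctured algebraic curve, with $n\geq2$. It carries an ample line bundle $L$ and a trivialisation of $K_X$. We write $t$ for a coordinate at $0$, and $\Omega_t$ for the induced holomorphic volume form on $X_t$.
\item The degeneration is \emph{maximal}: it has a semistable snc model, and its essential skeleton has dimension $n$.
\item We put $\ell=|\log|t||$. The Ricci-flat K\"ahler metric in $\ell^{-1}c_1(L)$ is $\omega_{CY,t}$, and $\mu_t$ is its volume measure normalised to mass one.
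\end{itemize}

\begin{thm}[\cite{Li23,Li26,BL}]\label{known}
For $0<|t|\ll1$ there are open sets $U_t\subset X_t$ carrying special Lagrangian $T^n$-fibrations, such that $\mu_t(X_t\setminus U_t)\to0$ as $t\to0$.
\end{thm}

Li \cite{Li23} proved this assuming a comparison property between the non-archimedean and real Monge-Amp\`ere equations. Hypersurface cases are treated in \cite{Li22,HJMM}. In \cite{Li26} Li deduced a sufficient form of the comparison property from the existence of valuatively independent bases, which Blum and Liu \cite{BL} constructed in general. These arguments fix a compact part of the smooth locus of the limiting potential before letting $t\to0$, so they give no rate.

There is a natural guess for the rate. The tori have size $\ell^{-1}$, and they are expected to degenerate over a set of codimension two in the base \cite{GW,KS}. The $\ell^{-1}$-neighbourhood of such a set has measure $\ell^{-2}$. We prove this bound up to a factor $\ell^{o(1)}$.

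\begin{Def}
A point $y\in X_t$ is \emph{$\Lambda$-flat} if it lies on a closed connected special Lagrangian $T$, and $|\Rm|\leq s^{-2}$ on $B(y,s)$ for $s=\Lambda\max(\diam T,\ell^{-1})$.
\end{Def}

\begin{thm}\label{main}
Let $(X,L)$ be any polarised maximal degeneration of CY manifolds. There is a constant $C$ such that, for $0<|t|\ll1$, an open subset $U_t$ of $(X_t,\omega_{CY,t},\Omega_t)$ carries a special Lagrangian $T^n$-fibration, and
\[
\mu_t(X_t\setminus U_t)\leq \ell^{-2}e^{C\sqrt{\log\ell}}=|\log|t||^{-2+o(1)}.
\]
The fibres are embedded, have the same phase and homology class, and have diameter at most $\ell^{-1}e^{C\sqrt{\log\ell}}$. For any fixed $\Lambda$, all points of $U_t$ are $\Lambda$-flat once $t$ is small enough.
\end{thm}

The exponent in this statement is optimal in every dimension.

\begin{thm}\label{sharp}
Let $X$ be the product of a polarised maximal degeneration of K3 surfaces with $n-2$ maximally degenerating elliptic curves. There are constants $\Lambda,C$ such that, for $0<|t|\ll1$, the set of points of $X_t$ which are not $\Lambda$-flat has $\mu_t$-measure at least $\ell^{-2}e^{-C\sqrt{\log\ell}}$.
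\end{thm}

\begin{rmk}
Theorem \ref{sharp} limits the almost flat region only. A fibration may extend beyond that region, as it does on K3 surfaces. We do not claim that the factor $e^{C\sqrt{\log\ell}}$ is optimal.
\end{rmk}

From the proof of Theorem \ref{known} we take just one semiflat region of definite measure. We deform its tori for as long as possible. The deformation stops if it meets high curvature, if the volume of balls drops, or if the tori become long and thin. The Chern-Weil formula confines high curvature to a set of about the right size, but a priori a thin wall of curvature could cut off a large part of $X_t$. Three observations deal with these obstacles.

\begin{itemize}
\item We record all the obstacles in one function $w$, whose derivative along any vector field $V$ is controlled by $\nabla V$ alone. By Bochner's formula, such a function has bounded variance at every scale. This rules out walls.
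\item The fibres are minimal, so the heat kernel entropy is almost monotone with the dimension $n$ of the base in place of $2n$. Its dissipation controls the square of the rate at which the tori change shape. Over $\log\ell$ scales the logarithmic distortion is therefore $O(\sqrt{\log\ell})$.
\item At the edge of the flat region, the period lattice of the tori forces uniform noncollapsing at a small scale. This lets us apply the small energy theorem of Chen and Donaldson \cite{CD} with fixed constants.
\end{itemize}

Several ideas are borrowed. Comparing small balls along flows with an $L^2$ bound on $\nabla V$ comes from Colding-Naber \cite{CN} and Kapovitch-Wilking \cite{KW}; see also \cite{BS}. The variance bound uses the duality argument behind Ne\v{c}as' pressure estimate. The entropy is Ni's version \cite{Ni} of Perelman's functional. Its use here reflects Calabi's formula \cite{Ca} for the Ricci curvature of a Monge-Amp\`ere metric as the square of the cubic form. The lattice argument is the commutator trick of Bieberbach and Gromov \cite{BK}.

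Section \ref{background} contains the quoted results and two lemmas on Ricci-flat manifolds. Section \ref{slag} develops the local theory of the tori. Both theorems are proved in section \ref{entropy}, and section \ref{further} lists what is left open.

\begin{Notation}
Constants $C,c>0$ depend only on the family, and $t$ is always small enough. Diameters of submanifolds are intrinsic, and $\II$ is the second fundamental form. We write $Vu$ for the derivative of $u$ along a vector field $V$. Inequalities involving derivatives of Lipschitz functions hold almost everywhere.
\end{Notation}

\section{Analytic background}\label{background}

\subsection{The initial semiflat region}

The proof of Theorem \ref{known} gives the following statement \cite[section 4.5]{Li23}, \cite{Li26,BL}. The perturbation of the tori is due to Zhang \cite{Zh}.

\begin{thm}\label{semiflat}
There are a ball $B$ in an $n$-dimensional face of the essential skeleton and a smooth function $\phi_0$ on $B$ with $D^2\phi_0>0$, with the following properties. On the chart $\mathrm{Log}^{-1}(B)\subset(\C^*)^n$ of $X_t$, where $\mathrm{Log}(z)=(\log|z_i|/\log|t|)_i$, local potentials of $\omega_{CY,t}$ converge smoothly to $\phi_0\circ\mathrm{Log}$ in the coordinates $\log z_i/\log|t|$. Over a smaller ball, the fibres of $\mathrm{Log}$ can be perturbed to a special Lagrangian fibration. At the scale of the fibres the perturbation tends smoothly to zero.
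\end{thm}

From now on we multiply lengths by a factor comparable to $\ell$, chosen so that these tori have volume one. We denote the rescaled fibre by $(M,g,\omega,\Omega)$, with $\Omega$ normalised so that $\mathrm{Re}\,\Omega$ calibrates the tori. Only the following facts are used.

\begin{enumerate}
\item[(a)] $\diam M\leq C\ell$, $\int_M|\Rm|^2\leq C\ell^{n-2}$, and $[\omega]=a\,c_1(L)$ with $a\geq1$.
\item[(b)] A connected open set $Y\subset M$ with $\Vol Y\geq c\ell^n$ is fibred by embedded special Lagrangian tori, of volume one, with $\diam\leq C$ and $|\II|=o(1)$. For $y\in Y$ we have $|\Rm|\leq C\ell^{-2}$ on $B(y,c\ell)$, and $\Vol B(y,s)\geq cs^n$ for $1\leq s\leq c\ell$.
\end{enumerate}

The diameter bound is proved in \cite{LT}. The curvature integral is a fixed multiple of $c_2(M)\cdot[\omega]^{n-2}$, and $a$ is comparable to $\ell$. Fact (b) follows from Theorem \ref{semiflat}.

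\subsection{Two regularity criteria}

\begin{thm}[Chen-Donaldson]\label{CDthm}
Given $n$ and $v>0$, there are $\epsilon_0,C$ with the following property. Take a compact Ricci-flat K\"ahler $n$-fold whose K\"ahler class is $a$ times an integral class, with $a\geq1$. If $\Vol B(z,1)\geq v$ and $\int_{B(z,1)}|\Rm|^2\leq\epsilon_0$, then $|\Rm|^2\leq C\int_{B(z,1)}|\Rm|^2$ on $B(z,1/4)$.
\end{thm}

\begin{proof}
This is \cite[Thm.~1]{CD}, which is stated under global standing assumptions, including a diameter bound. We recall the argument to show that our hypotheses suffice. It is enough to bound the curvature on $B(z,1/2)$. Then $\Delta|\Rm|\geq-C|\Rm|$, and the mean value inequality applies.

If there is no such bound, some sequence with energy tending to zero has a noncollapsed limit with a singular point in the unit ball. The regular part of that ball is flat. As in \cite[section 2]{CD}, an iterated tangent cone is $\C^{n-k}\times\C^k/\Gamma$, where $k\geq2$ and $\Gamma\subset U(k)$ is nontrivial and acts freely on the sphere. The case $k=2$ requires a definite amount of energy \cite[Thm.~8.1]{CCT}, so $k\geq3$.

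The cone is a limit of rescaled metrics $\omega_i$, whose classes are $a_i$ times integral classes with $a_i\to\infty$. By \cite[Thm.~3]{CD}, the smooth convergence on $\{|z'|<2,\ \frac12<|z''|<2\}/\Gamma$ can be realised by holomorphic embeddings. Write $\omega_i=d\vartheta_i$ on $\Sigma=\{0\}\times S^{2k-1}/\Gamma$. By \cite[Prop.~1]{CD}, which concerns arbitrary compact polarised K\"ahler manifolds, $\int_\Sigma\vartheta_i\wedge\omega_i^{k-1}\to\infty$. This contradicts the smooth convergence.
\end{proof}

\begin{lem}\label{gap}
Suppose $\Vol B(z,r)$ is at least $1-q$ times its Euclidean value, where $0<q\leq q_0(n)$. Then $r^4|\Rm|^2(z)\leq Cq^{1/3}$.
\end{lem}

\begin{proof}
By Anderson's theorem \cite{An}, the metric has bounded geometry to all orders at scale $cr$ around $z$. Gray's expansion \cite{Gr} then shows that, for $u\leq c$, the volume ratio of $B(z,ur)$ is $1-c_n|\Rm|^2(z)r^4u^4+O(u^6)$ with $c_n>0$. By Bishop-Gromov this ratio is at least $1-q$. Take $u=q^{1/6}$.
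\end{proof}

\subsection{Heat kernel and variance estimate}

Let $\rho=\rho_{x,\tau}=e^{-f}$ be the heat kernel of $M$ based at $x$, and let $d=d(x,\cdot)$. We also regard $\rho$ as a probability measure. The estimates of Li-Yau \cite{LY} and Hamilton \cite{Ha} give
\begin{equation}\label{heat}
ce^{-d^2/3\tau}\leq\rho\cdot\Vol B(x,\sqrt\tau)\leq Ce^{-d^2/5\tau},\qquad
\sqrt\tau|\nabla f|\leq C(1+d/\sqrt\tau).
\end{equation}
We normalise the entropy with half the real dimension:
\[
W_x(\tau)=\int(\tau|\nabla f|^2+f)\rho-\frac n2\log\tau .
\]
By (\ref{heat}),
\begin{equation}\label{Wvol}
W_x(\tau)=\log\big(\tau^{-n/2}\Vol B(x,\sqrt\tau)\big)+O(1).
\end{equation}
The $\tau$-derivative of $\int f\rho$ is $\int|\nabla f|^2\rho=\int\rho\Delta f$. By Bochner's formula its second derivative is $-2\int|\nabla^2f|^2\rho$. Hence
\begin{equation}\label{Wder}
\tau W_x'=2\tau\int\rho\Delta f-2\tau^2\int|\nabla^2f|^2\rho-\frac n2 .
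\end{equation}

Let $\eta=\eta_{x,\tau}$ be the probability density proportional to $e^{-d/\sqrt\tau}$. By (\ref{heat}) and volume comparison, $\rho\leq C\eta$.

\begin{lem}[Variance estimate]\label{variance}
Let $u$ be Lipschitz, and suppose that
\[
\int|Vu|\,\eta\leq a\Big(\int|\nabla V|^2\eta\Big)^{1/2}
\]
for all smooth vector fields $V$. Then $\mathrm{Var}_\rho(u)\leq Ca^2$.
\end{lem}

\begin{proof}
Put $s=\sqrt\tau$. Outside $B(x,4ns)$ we have $\Delta d\leq1/(2s)$ as distributions. If $v$ vanishes on this ball, testing against $v^2\eta$ gives $\int v^2\eta\leq4s\int|v||\nabla v|\eta$. Using a cutoff and the Poincar\'e inequality on $B(x,8ns)$ \cite{Bu}, we obtain $\mathrm{Var}_\eta(v)\leq Cs^2\int|\nabla v|^2\eta$ for all $v$.

At the cost of constants, replace $\eta$ by a comparable smooth probability density with $|\nabla\log\eta|\leq2/s$. Norms below are in $L^2(\eta)$. We may assume $\int u\eta=0$, and solve $\mathrm{div}(\eta\nabla h)=u\eta$ with $h\in C^2$. The Poincar\'e inequality gives $\norm{\nabla h}\leq Cs\norm u$, and therefore $\norm{\Delta h}\leq C\norm u$. Bochner's formula reads
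\[
\int|\nabla^2h|^2\eta=\int\Big((\Delta h)^2\eta+\Delta h\,\langle\nabla\eta,\nabla h\rangle-\nabla^2h(\nabla\eta,\nabla h)\Big),
\]
so $\norm{\nabla^2h}\leq C\norm u$. By approximation the hypothesis applies to $V=\nabla h$. Thus $\norm u^2=-\int(Vu)\eta\leq Ca\norm u$. Finally use $\rho\leq C\eta$.
\end{proof}

\subsection{Volume of balls along a flow}

Let $\psi(u)=\min\{1,(2-u)_+\}$, and let $\gamma_{yz}$ be a minimal geodesic from $y$ to $z$. Define
\[
\Phi_sq(y)=\int q(z)\psi\Big(\frac{d(y,z)}s\Big)dz,
\]
\[
\mathcal M_sv(y)=\frac1{\Vol B(y,2s)}\int_{B(y,2s)}\Big(v(z)+\frac1s\int_{\gamma_{yz}}v\Big)dz .
\]

\begin{lem}\label{flow}
If $q$ is Lipschitz and $|q|\leq1$, then
\[
|V(\Phi_sq)|(y)\leq\int_{B(y,2s)}|Vq|+C\Vol B(y,2s)\,\mathcal M_s|\nabla V|(y).
\]
For $v\geq0$ we have $\int_{B(x,s)}(\mathcal M_sv)^2\leq C\int_{B(x,10s)}v^2$.
\end{lem}

\begin{proof}
Move both $y$ and the variable of integration $z$ by the flow of $V$. Then $q(z)$ changes at the rate $Vq$, and the volume form at the rate $\mathrm{div}\,V$. The distance $d(y,z)$ changes at a rate at most $\int_{\gamma_{yz}}|\nabla V|$. This gives the first bound. The second follows from $(\mathcal M_sv)^2\leq3\mathcal M_s(v^2)$, volume doubling, and the segment inequality \cite[Thm.~2.11]{CC}:
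\[
\int_{B(x,3s)}\int_{B(x,3s)}\Big(\int_{\gamma_{yz}}v^2\Big)dy\,dz\leq Cs\Vol B(x,3s)\int_{B(x,6s)}v^2 .\qedhere
\]
\end{proof}

\section{Special Lagrangian geometry}\label{slag}

Let $C_0\geq1$ be a constant, to be chosen in Proposition \ref{drift}, and set
\[
N=\log\ell,\qquad\lambda=C_0\sqrt N,\qquad K=e^\lambda,\qquad R=K^{10},\qquad r=R^{-n}.
\]
Any fixed power of $N$ is much smaller than $K$, and any fixed power of $K$ is much smaller than $\ell$. We also use four small numbers
\[
\delta\gg\theta\gg\epsilon\gg\kappa .
\]
Each has the form $K^{-k}$, with $k$ large in terms of $n$ and the preceding exponents. In an expression $K^{\pm C}$ the exponent depends only on $n$, and not on these four choices. \emph{The constants $C,c$ below do not depend on $C_0$}, although the required smallness of $t$ does.

Consider the open set
\[
\mathcal A=\big\{y:\ |\Rm|<\delta\text{ on }\overline B(y,10R),\ \ \Vol B(y,R)>K^{-2}R^n\big\}.
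\]

\begin{Def}
An immersed $n$-torus $\iota:T\to M$ is \emph{admissible} if it is calibrated by $\mathrm{Re}\,\Omega$, has volume one, meets $\mathcal A$, and satisfies
\[
\diam T<K^2,\qquad\diam T\cdot\sup|\II|<c_0 .
\]
Here $c_0$ is a small dimensional constant.
\end{Def}

By (b), the fibres of $Y$ are admissible. If $y$ lies on an admissible torus, then
\begin{equation}\label{ontorus}
|\Rm|<\delta\text{ on }B(y,9R),\qquad\Vol B(y,2R)>K^{-2}R^n .
\end{equation}

\subsection{A priori estimates}

\begin{lem}\label{apriori}
Let $T$ be admissible, with an $L^2$-orthonormal basis $\alpha_1,\dots,\alpha_n$ of harmonic $1$-forms. Put $G_{ij}=\langle\alpha_i,\alpha_j\rangle$. Then
\[
|\nabla^k\II|+|\nabla^{k+1}\alpha_i|\leq C_k\delta^{1/2}\quad(k\geq0),\qquad|G-\Id|\leq CK^2\delta^{1/2}.
\]
If $\hat T$ is a finite cover of diameter at most $R$, then every $1$-form $\beta$ on $\hat T$ orthogonal to the harmonic forms satisfies
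\begin{equation}\label{spectral}
\norm\beta_{L^2}\leq C\diam\hat T\,\norm{(d+d^*)\beta}_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
Put $\delta_1=\delta(\diam T)^2$, and rescale so that $\diam T=1$. During the rescaled computation, integrals and norms refer to the normalised volume measure, and the $\alpha_i$ are orthonormal for it. The ambient curvature and its derivatives are $O(\delta_1)$ near $T$, and $a=\sup|\II|<c_0$.

Elliptic estimates on $T$ are uniform. Indeed the Sobolev and Poincar\'e constants depend only on diameter and curvature, and interior estimates can be made in exponential charts. Simons' equation gives $|\nabla^k\II|\leq C_k(\norm\II_2+\delta_1)$. By the Gauss equation, the curvature of $T$ and its derivatives are $O(a^2+\delta_1)$. Bochner's formula and elliptic regularity then give
\begin{equation}\label{alphaest}
|\nabla^{k+1}\alpha_i|\leq C_k(a+\delta_1^{1/2}).
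\end{equation}
Since $G$ has mean $\Id$, it follows that $|G-\Id|\leq C(a+\delta_1^{1/2})$, which is small.

Local primitives of the $\alpha_i$ are thus coordinates, with inverse metric $G$. The formula for the Christoffel symbols gives $|\nabla\alpha_i|\leq C|\nabla G|$. Multiply the identity
\[
\tfrac12\Delta G_{ij}=\langle\nabla\alpha_i,\nabla\alpha_j\rangle+\Ric_T(\alpha_i,\alpha_j)
\]
by $(G-\Id)_{ij}$ and integrate. The first term on the right is absorbed, and the Poincar\'e inequality yields $\norm{G-\Id}_2+\norm{\nabla G}_2\leq C\norm{\Ric_T}_2$. Therefore
\[
\int\mathrm{scal}_T=-\sum_i\norm{\nabla\alpha_i}_2^2+O\big(\norm{G-\Id}_2\norm{\Ric_T}_2\big)=O\big(\norm{\Ric_T}_2^2\big).
\]
As $T$ is minimal, $\mathrm{scal}_T=-|\II|^2+O(\delta_1)$. Hence $\norm\II_2^2\leq Ca^2\norm\II_2^2+C\delta_1$. For small $c_0$ this gives $\norm\II_2\leq C\delta_1^{1/2}$, and so $a\leq C\delta_1^{1/2}$. The original torus has volume one, so its diameter is at least $c$ by volume comparison. Scaling back proves the pointwise bounds.

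For (\ref{spectral}), write $\beta=\sum b_i\alpha_i$. Subtracting the means of the $b_i$ changes $\beta$ by a harmonic form, so
\[
\norm\beta\leq C\diam\hat T\,\norm{\nabla b}\leq C\diam\hat T\,\big(\norm{\nabla\beta}+\delta^{1/2}\norm\beta\big).
\]
Bochner's formula gives $\norm{\nabla\beta}\leq\norm{(d+d^*)\beta}+C\delta^{1/2}\norm\beta$, and the terms containing $\delta$ are absorbed.
\end{proof}

We record two consequences. First, trivialise the normal bundle by orthonormalising the $J\alpha_i^\sharp$, and let $\mathcal N(s)=T\times B^n(s)$. By the Jacobi equation, the normal exponential map $\mathcal N(4R)\to M$ is a local diffeomorphism. It pulls $g$ back to the product metric up to an error $K^C\delta^{1/2}$ in $C^5$. In particular
\begin{equation}\label{volupper}
\Vol B(y,2R)\leq CR^n\qquad\text{for }y\in\iota(T).
\end{equation}

Second, integrating the $\alpha_i$ defines the Albanese map from $T$ to a flat torus. It is a local diffeomorphism and an isomorphism on $\pi_1$, hence an almost isometric diffeomorphism. We measure the \emph{shape} of $T$ by
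\[
\varphi(T)=\log\frac{C_n}{\min\{\norm\alpha_{L^2}:\ \alpha\neq0\text{ harmonic with integer periods}\}} .
\]
By Minkowski's theorem we can fix $C_n$ so that $\varphi\geq0$. The transference theorem for lattices gives $\diam T\leq Ce^{\varphi(T)}$.

\subsection{Uniqueness}

\begin{lem}\label{unique}
If two admissible tori satisfy $\iota(p)=\iota'(p')$, then small neighbourhoods of $p$ and $p'$ have the same image.
\end{lem}

\begin{proof}
Let $y=\iota(p)$, and let $\Psi:\mathcal N(4R)\to M$ be the normal exponential map of $T$. Starting from any preimage of $y$ in $\mathcal N(R)$, we can lift $B(y,2R)$ along minimal geodesics. Different preimages give disjoint lifts. By (\ref{ontorus}) there are at most $CK^2$ such preimages.

Let $T''$ be the component of the fibre product $T'\times_M\mathcal N(4R)$ through $(p',p)$, with the metric pulled back from $T'$. The closed ball of radius $R/2$ about this point is compact and projects into $\mathcal N(R)$. Take a minimal geodesic of length $s\leq R/4$ from $(p',p)$. Each of its points is within $K^2$ of a point over $p'$, so we find at least $s/(3K^2)$ different preimages of $y$. Thus $s\leq CK^4\ll R$. It follows that $T''$ is compact, with diameter at most $CK^4$.

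By Lemma \ref{apriori}, the $B^n$-coordinates have Hessian at most $K^C\delta^{1/2}$ on $T''$. Each has a critical point and a zero. So $T''$ is the graph of a normal field $\xi$ over a finite cover $\hat T$ of $T$, with $\diam\hat T\leq CK^4$. The $1$-form $\beta=\omega(\xi,\cdot)$ vanishes at the base point, and $\norm\beta_{C^2}\leq K^C\delta^{1/2}$.

The linearised special Lagrangian operator is $d+d^*$ \cite{Mc}. Both $\beta$ and $0$ solve the nonlinear equation, so
\[
\norm{(d+d^*)\beta}_{C^{0,1/2}}\leq C\norm\beta_{C^{1,1/2}}^2 .
\]
Split $\beta=\beta_0+\beta_1$ orthogonally, with $\beta_0$ harmonic. By (\ref{spectral}) and Schauder estimates, $\norm{\beta_1}_{C^{1,1/2}}\leq K^C\norm{(d+d^*)\beta}_{C^{0,1/2}}$. The form $\beta_0$ is a constant combination of the $\alpha_i$ and equals $-\beta_1$ at the base point, so it obeys the same bound. Hence $\norm\beta_{C^{1,1/2}}\leq K^C\delta^{1/2}\norm\beta_{C^{1,1/2}}$, and $\beta=0$.
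\end{proof}

\subsection{The fibration and its shape function}

Let $\mathcal F$ be the set of tori which can be joined to a fibre of $Y$ by a path of admissible tori. They are all homologous. Let $U$ be the union of their images.

\begin{prop}\label{fibration}
The set $U$ is open, and has the following properties.
\begin{enumerate}
\item An open subset $U^\circ$ of full measure in $U$ is a smooth fibre bundle whose fibres are embedded members of $\mathcal F$. Its volume measure has the form $j\,d\mathrm{vol}_T\,db$, where $db$ is a measure on the base and $|j-1|\leq CK^2\delta^{1/2}$.
\item The shape $\varphi$ defines a locally Lipschitz function on $U$, with $|\nabla\varphi|\leq C\delta^{1/2}$.
\item If $y_k\in U$ converge to $y\in\mathcal A$ and $\varphi(y_k)\leq\lambda$, then $y\in U$.
\end{enumerate}
\end{prop}

\begin{proof}
By McLean's theorem \cite{Mc}, the special Lagrangian immersions near a member of $\mathcal F$, taken modulo reparametrisation, form an $n$-manifold. Its tangent space is the space of harmonic $1$-forms. These immersions again belong to $\mathcal F$. Since $G$ is invertible, the evaluation map $T\times B^n\to M$ of this family is a local diffeomorphism. Thus $U$ is open. By Lemma \ref{unique} the families define a smooth foliation of $U$.

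Each $\iota\in\mathcal F$ is a finite covering of a leaf. Loops coming from $T$ have trivial holonomy, so every leaf is compact with finite holonomy group. By Reeb stability it has a saturated neighbourhood $(\tilde\Sigma\times B^n)/H$. Here $\tilde\Sigma$ is the holonomy cover, and the finite group $H$ acts linearly and effectively on $B^n$. The leaves with trivial holonomy therefore fill an open set $U^\circ$ of full measure, and they form a fibre bundle.

The leaves are calibrated, so the volume of the holonomy cover is locally constant on $U$. It equals one on $Y$, and $U$ is connected. Hence each member of $\mathcal F$ with image in $U^\circ$ is an embedding. If $db$ is the volume form of the $L^2$-metric on the base, then $j=(\det G)^{1/2}$. This proves (1).

Now $\varphi$ is well defined on $U^\circ$, and so on $U$ by continuity in the local families. Locally it is a maximum of finitely many smooth functions. A normal variation $\xi$ changes the induced metric at the rate $-2\langle\II,\xi\rangle$, which gives (2).

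In (3), the tori through $y_k$ have volume one and diameter at most $CK$, and they satisfy Lemma \ref{apriori}. After reparametrisation a subsequence converges smoothly to a special Lagrangian immersion through $y$. The limit satisfies the strict inequalities required for admissibility. Its McLean family contains members of the sequence, so it belongs to $\mathcal F$.
\end{proof}

A Killing field preserves the shape. The next lemma makes this quantitative. It is essential that $V$ appears on the right only through its derivative.

\begin{lem}\label{shape}
For any smooth vector field $V$ and almost every fibre $T$ of $U^\circ$,
\[
\norm{V\varphi}_{L^2(T)}\leq C\norm{(\mathcal L_Vg)|_T}_{L^2(T)}+K^{-1}\norm{\nabla V}_{L^2(T)},
\]
where $|_T$ denotes restriction to the tangent spaces of $T$.
\end{lem}

\begin{proof}
Put $\beta=\omega(V,\cdot)|_T$. Then $d\beta=(\mathcal L_V\omega)|_T$ and $d*\beta=\pm(\mathcal L_V\mathrm{Im}\,\Omega)|_T$. Both are $O(|\nabla V|)$, because $\omega$ and $\Omega$ are parallel. By (\ref{spectral}), $\beta=\beta_0+\beta_1$ with $\beta_0$ harmonic and $\norm{\beta_1}_2\leq CK^2\norm{\nabla V}_2$.

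For $y\in T$, let $\xi_y$ be the McLean deformation field which equals $V^\perp$ at $y$. Its harmonic form differs from $\beta_0$ by $O(|\beta_1(y)|)$. Hence
\[
\norm{\xi_y-V^\perp}_2\leq C\big(|\beta_1(y)|+\norm{\beta_1}_2\big).
\]
Fix a cohomology class attaining the minimum in $\varphi(T)$. Let $\mathcal D(\dot h)$ be the first variation of the logarithm of its harmonic norm under a variation $\dot h$ of the metric on $T$. Harmonic forms have almost constant length, so $|\mathcal D(\dot h)|\leq C\norm{\dot h}_2$. By diffeomorphism invariance, $\mathcal D$ vanishes on Lie derivatives along tangent fields. Thus $\mathcal D((\mathcal L_Vg)|_T)=-2\mathcal D(\langle\II,V^\perp\rangle)$, and
\[
V\varphi(y)=2\mathcal D(\langle\II,\xi_y\rangle)=-\mathcal D\big((\mathcal L_Vg)|_T\big)+O\big(\delta^{1/2}\norm{\xi_y-V^\perp}_2\big).
\]
Take the $L^2$-norm in $y$.
\end{proof}

\subsection{Propagation of flatness}

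The constants in Theorem \ref{CDthm} depend on $v$ in an unknown way, and (\ref{ontorus}) only supplies $v\geq K^{-C}$. We get round this with the lattice of the torus.

\begin{prop}\label{propagate}
Let $y\in U$, and suppose $\int_{B(y,200R)}|\Rm|^2\leq\epsilon$. Then on $B(y,100R)$ we have $|\Rm|\leq K^C\epsilon^{1/2}$, and the injectivity radius is at least $100r$.
\end{prop}

\begin{proof}
Let $s\leq150R$ be maximal such that $|\Rm|\leq\delta$ on $B(y,s)$. By (\ref{ontorus}), $s\geq9R$. By \cite{CGT}, $\mathrm{inj}(y)\geq cK^{-2}R^{1-n}\geq100r$.

Write $\approx$ for equality up to $K^C\delta^{1/2}$. Pull the metric back to $B_s\subset T_yM=\C^n$ by $\Psi=\exp_y$. By the Jacobi equation, geodesics are $\approx$ straight lines, and parallel transport along them is $\approx\Id$. If $\Psi(z_0)=\Psi(z_1)$, there is a unique germ $\sigma$ with $\Psi\sigma=\Psi$ and $\sigma(z_0)=z_1$. Call it a \emph{deck map}. It is a holomorphic isometry, so
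\[
\sigma(z)\approx z_1+H(z-z_0),\qquad H\in U(n).
\]
It continues along segments from $z_0$, with this estimate, while the right side stays in $B_{s-r/100}$. A deck map moving $0$ by at most $s/10$ extends to $B_{s/2}$. One moving $0$ by less than $100r$ is the identity.

\medskip\noindent\emph{Claim.} If $z_0\neq z_1$ lie in $B_{s-r/10}$ and $|z_0-z_1|\leq r/20$, then $\norm{H-\Id}\geq10^{-3}$.
\medskip

Suppose not, and put $P=H-\Id$. For $0\leq u\leq1$ the affine image of $uz_0$ is $z_1-z_0+uz_0-(1-u)Pz_0$, which lies in $B_{s-r/20}$. So $\sigma$ continues to the origin, with $|\sigma(0)|\leq s/500$, and then to $B_{s/2}$.

Choose independent vectors $v_1,\dots,v_n$ of length at most $CK^2$ in the period lattice of a torus $T\in\mathcal F$ through $y$. Regard them as vectors in $T_yT$. Their determinant is at least $1/2$ in absolute value, so each has length at least $r$. Fix one of them, $v$. The frame $\alpha_i,J\alpha_i$ is almost parallel along $T$. Therefore the loop in $T$ with period $v$ gives a deck map $\gamma_0$ which is $\approx$ translation by $v$.

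Define $\gamma_{k+1}=\sigma\gamma_k\sigma^{-1}\gamma_k^{-1}$. By induction, $\gamma_k$ is within $C^kK^C\delta^{1/2}$ of translation by $P^kv$ on $B_{s/2}$, with dimensional constants. Indeed composition gives the next bound on $B_{s/4}$. It extends to $B_{s/2}$ at the cost of a constant factor, because every deck map is $\approx$ affine.

Let $k$ be the first index with $|P^kv|<r$. Then $1\leq k\leq C\log K$, so the error is still $K^C\delta^{1/2}$. Thus $|\gamma_k(0)|<2r$. Hence $\gamma_k$ is the identity, and $P^kv\approx0$. If $k\geq2$, then since $P$ is a normal matrix,
\[
r^2\leq|P^{k-1}v|^2\leq|P^kv|\,|P^{k-2}v|\approx0,
\]
which is impossible. So $Pv_i\approx0$ for every $i$. The $v_i$ span a Lagrangian plane and $P$ is complex linear, so $P\approx0$. Now $\sigma(0)\approx z_1-z_0$, which forces $\sigma$ to be the identity. This contradicts $z_0\neq z_1$ and proves the claim.

Since $U(n)$ is compact, the claim shows that $\Psi$ is at most $C(n)$-to-one on each ball of radius $r/40$ inside $B_{s-r/10}$. Consequently $\Vol B(z,r)\geq c(n)r^{2n}$ for every $z\in\overline B(y,s)$. Theorem \ref{CDthm}, applied at scale $r$, gives $|\Rm|\leq Cr^{-n}\epsilon^{1/2}<\delta$ on $B(z,r/4)$. By maximality $s=150R$, and the curvature bound follows. The injectivity radius bound follows from (\ref{ontorus}), volume comparison and \cite{CGT}.
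\end{proof}

\section{Entropy estimates and SYZ fibration}\label{entropy}

\subsection{The test function}

Let $\mathfrak v$ be the value of $\Phi_r1$ in Euclidean space $\R^{2n}$. Define on all of $M$
\[
F=\log\frac{R^n}{\Phi_R1},\qquad q=1-\frac{\Phi_r1}{\mathfrak v},\qquad Q=\Phi_{20R}\,q .
\]
The function $F$ detects loss of volume at scale $R$, and $Q$ detects curvature. By volume comparison $0\leq q\leq1$, and $q(z)$ is at least the relative volume deficit of $B(z,r)$. Also $|\nabla q|\leq C/r$, and $F,Q$ are $K^C$-Lipschitz.

\begin{lem}\label{detect}
\begin{enumerate}
\item If $F(y)\leq5\lambda/4$ and $Q(y)\leq2\theta$, then $y\in\mathcal A$.
\item If $y\in U$ and $\int_{B(y,200R)}|\Rm|^2\leq\epsilon$, then $Q(y)<\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $\Vol B(y,R)\geq cK^{-5/4}R^n>K^{-2}R^n$. Let $z\in\overline B(y,10R)$. Then $q\geq q(z)/2$ on $B(z,cq(z)r)$, and this ball has volume at least $K^{-C}q(z)^{2n}$. So $q(z)^{2n+1}\leq K^C\theta$. By Lemma \ref{gap} and the choice of $\theta$, we get $|\Rm|(z)<\delta$.

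In (2), Proposition \ref{propagate} gives $q\leq K^C\epsilon^{1/2}$ on $B(y,40R)$. Hence $Q(y)\leq K^C\epsilon^{1/2}<\theta$.
\end{proof}

Our test function is
\[
w=\begin{cases}\min\big\{\lambda,\ \varphi+(F-\lambda/4)_++\lambda(Q/\theta-1)_+\big\}&\text{on }U,\\ \lambda&\text{on }M\setminus U.\end{cases}
\]
By Lemma \ref{detect}(1) and Proposition \ref{fibration}(3), the closure of $\{w<\lambda\}$ is contained in $U$. Thus $w\geq0$ is Lipschitz on $M$, with constant $K^C/\theta$. By (b) and Lemma \ref{detect}(2), $w\leq C$ on $Y$.

The exceptional sets are
\[
Z=\Big\{y:\int_{B(y,KR)}|\Rm|^2>\epsilon\Big\},\qquad
E=\Big\{x:\sup_{s>0}\frac{\Vol(Z\cap B(x,s))}{\Vol B(x,s)}>\kappa\Big\}.
\]
Since $Z$ is open, $Z\subset E$. The maximal inequality, Fubini's theorem and (a) give
\begin{equation}\label{Evol}
\Vol E\leq C\kappa^{-1}\Vol Z\leq C(\kappa\epsilon)^{-1}(KR)^{2n}\ell^{n-2}.
\end{equation}
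We shall prove that $M\setminus E\subset U$.

By Lemma \ref{detect}(2), every vector field $V$ satisfies
\begin{equation}\label{Vw}
|Vw|\leq1_U|V\varphi|+1_{\{F>\lambda/4\}}|VF|+\frac\lambda\theta1_Z|VQ| .
\end{equation}
Lemma \ref{flow} gives $|VF|\leq C\mathcal M_R|\nabla V|$ and $|Vq|\leq C\mathcal M_r|\nabla V|$. Apply it once more to $Q$, and sum its $L^2$ bound over covers with bounded overlap. Together with Lemma \ref{shape} and Proposition \ref{fibration}(1), this shows that for every $y$,
\begin{equation}\label{local}
\int_{B(y,R)}\Big(1_U|V\varphi|^2+|VF|^2+R^{-4n}|VQ|^2\Big)\leq C\int_{B(y,300R)}|\nabla V|^2 .
\end{equation}
We choose $\kappa$ so that
\begin{equation}\label{kappa}
\lambda\theta^{-1}R^{2n}\kappa^{1/2}\leq K^{-1}.
\end{equation}

\begin{prop}\label{concentration}
If $x\notin E$ and $\tau\geq R^2$, then $\rho=\rho_{x,\tau}$ satisfies
\[
\rho(Z)\leq C\kappa,\qquad\mathrm{Var}_\rho(F)+\mathrm{Var}_\rho(w)\leq C .
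\]
\end{prop}

\begin{proof}
The density $\eta=\eta_{x,\tau}$ is an average of normalised indicator functions of balls centred at $x$. So $\eta(Z)\leq\kappa$, which gives the first bound. Also $\eta$ varies by a bounded factor on each ball of radius $300R$. Hence we may sum (\ref{local}) with the weight $\eta$. By (\ref{Vw}), (\ref{kappa}) and Cauchy-Schwarz, both $F$ and $w$ satisfy the hypothesis of Lemma \ref{variance} with $a=C$.
\end{proof}

\subsection{Entropy estimate I: monotonicity}

Fix any $y\in M$ and $\tau\geq R^2$, and write $\rho_{y,\tau}=e^{-f}$. Let $U'$ be the union of the fibres of $U^\circ$ which meet $B(y,N\sqrt\tau)$. Let $\Pi$ be the orthogonal projection to the normal space of the fibres on $U'$, and the identity elsewhere. Put
\[
D_y(\tau)=\tau^2\int\Big|\nabla^2f-\frac\Pi{2\tau}\Big|^2\rho,\qquad b_y(\tau)=\rho(M\setminus U).
\]
Since $\Pi$ vanishes along the fibres of $U'$, and $|\Pi|^2\leq2n$,
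\begin{equation}\label{Dcontrols}
\tau^2\int_{U'}\big|(\nabla^2f)|_T\big|^2\rho\leq D_y,\qquad\tau^2\int|\nabla^2f|^2\rho\leq2D_y+n .
\end{equation}

\begin{prop}\label{monotone}
We have $D_y(\tau)\leq-\tau W_y'(\tau)+Cb_y(\tau)+N^{-1}$.
\end{prop}

\begin{proof}
Expand the square. We have $\langle\Pi,\nabla^2f\rangle=\Delta f-1_{U'}\tr_T\nabla^2f$, while $|\Pi|^2$ equals $n$ on $U'$ and $2n$ elsewhere. With (\ref{Wder}) this gives
\[
2D_y=-\tau W_y'+\frac n2\rho(M\setminus U')+2\tau\int_{U'}\rho\tr_T\nabla^2f .
\]
By (\ref{heat}), $\rho(M\setminus U')\leq b_y+Ce^{-N^2/6}$.

Each fibre is closed and minimal, so $\int_T\tr_T\nabla^2f=\int_T\Delta_Tf=0$. On a fibre of $U'$ we have $|\nabla f|\leq CN/R$, and the diameter is less than $K^2$. Hence $j\rho$ is constant along the fibre up to a factor $1+O(K^{-1})$. Integrating first along the fibres, we bound the last term by
\[
CK^{-1}\tau\int_{U'}\big|(\nabla^2f)|_T\big|\rho\leq CK^{-1}D_y^{1/2}\leq D_y+CK^{-2}.\qedhere
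\]
\end{proof}

\subsection{Entropy estimate II: distortion of the fibres}

\begin{prop}\label{drift}
For a suitable $C_0$, every $x\notin E$ satisfies
\[
m(\tau):=\int w\rho_{x,\tau}\leq\lambda/4\qquad\text{for all }\tau\geq\tau_0:=(NR)^2 .
\]
\end{prop}

\begin{proof}
For $\tau\geq\ell^2$, facts (a), (b) and (\ref{heat}) give $\rho_{x,\tau}(Y)\geq c$. Since $w\leq C$ on $Y$, Proposition \ref{concentration} gives $m(\tau)\leq C$.

Now suppose $m\leq\lambda/2$ on $[\tau_*,\infty)$, where $\tau_0\leq\tau_*\leq\ell^2$. We shall show that $m(\tau_*)\leq C_1\sqrt N$, with $C_1\geq1$ independent of $C_0$. If we take $C_0=4C_1$, the proposition then follows by continuity in $\tau$.

\medskip\noindent\emph{Step 1: the total dissipation is bounded.} Since $w=\lambda$ off $U$, Chebyshev's inequality gives
\begin{equation}\label{bsmall}
b_x(\tau)\leq C\lambda^{-2}\leq C/N\qquad(\tau\geq\tau_*).
\end{equation}
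Let $\tau\in[\tau_*,\ell^2]$. By (\ref{Wvol}), (a) and (b), we have $W_x(\ell^2)\geq-C$. The range of $\log\tau$ has length at most $2N$. Integrating Proposition \ref{monotone} therefore gives
\begin{equation}\label{upper}
0\leq\int_\tau^{\ell^2}D_x(\sigma)\frac{d\sigma}\sigma\leq W_x(\tau)+C .
\end{equation}

To bound $W_x(\tau)$ from above, apply the same proposition at every base point $y$:
\[
W_y(\tau)\leq W_y(R^2)+C\int_{R^2}^\tau b_y(\sigma)\frac{d\sigma}\sigma+2 .
\]
We average over $y$ against $\rho=\rho_{x,\tau}$. By the semigroup property the average of $b_y(\sigma)$ is $b_x(\tau+\sigma)$, which is controlled by (\ref{bsmall}). By (\ref{Wvol}) and volume comparison,
\[
W_y(R^2)=-F(y)+O(1),\qquad W_y(\tau)\geq W_x(\tau)-C\log\big(2+d(x,y)/\sqrt\tau\big).
\]
Thus
\begin{equation}\label{WF}
W_x(\tau)\leq-\int F\rho+C .
\end{equation}
We have $F\geq-C$ on $U$ by (\ref{volupper}), and $F\geq-C\lambda$ everywhere by Bishop's inequality. So $\int F\rho\geq-C$ by (\ref{bsmall}). Combining (\ref{upper}) and (\ref{WF}), we obtain both
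\begin{equation}\label{total}
\int_{\tau_*}^{\ell^2}D_x(\sigma)\frac{d\sigma}\sigma\leq C
\end{equation}
and $\int F\rho\leq C$. The latter bound and Proposition \ref{concentration} imply
\begin{equation}\label{Fsmall}
\rho_{x,\tau}(\{F>\lambda/4\})\leq C\lambda^{-2}\qquad(\tau_*\leq\tau\leq\ell^2).
\end{equation}

\medskip\noindent\emph{Step 2: the mean of $w$ moves slowly.} Put $V=\nabla f$, so that $m'=\int(Vw)\rho$ and $\mathcal L_Vg=2\nabla^2f$. Let $B=B(x,N\sqrt\tau)$. By (\ref{heat}), and since $\sqrt\tau\leq e^N$,
\[
\tau\int_{M\setminus B}|Vw|\rho\leq K^C\theta^{-1}e^{N-N^2/6}\leq K^{-1}.
\]
As $\tau\geq\tau_0$, we have $|\nabla f|\leq C/R$ on the doubled ball $2B$. So we may sum (\ref{local}) over a cover of $B$ with the weight $\rho$. Write $D=D_x(\tau)$. Using (\ref{Dcontrols}), the three terms of (\ref{Vw}) contribute
\begin{align*}
\tau\int_{B\cap U}|V\varphi|\rho&\leq CD^{1/2}+CK^{-1}(1+D)^{1/2},\\
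\tau\int_{B\cap\{F>\lambda/4\}}|VF|\rho&\leq C\lambda^{-1}(1+D)^{1/2},\\
\tau\int_{B\cap Z}\frac\lambda\theta|VQ|\rho&\leq CK^{-1}(1+D)^{1/2}.
\end{align*}
The first line is Lemma \ref{shape}, integrated over the fibres of $U'$. The second uses (\ref{Fsmall}). The third uses $\rho(Z)\leq C\kappa$ and (\ref{kappa}).

Altogether $\tau|m'|\leq C(D^{1/2}+\lambda^{-1})$. By (\ref{total}) and Cauchy-Schwarz,
\[
m(\tau_*)\leq m(\ell^2)+C\sqrt N+CN/\lambda\leq C_1\sqrt N .\qedhere
\]
\end{proof}

\subsection{The SYZ fibration}

From here on $C_0$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\notin E$. By Proposition \ref{drift}, the set $\{w\leq\lambda/2\}$ has $\rho_{x,\tau_0}$-measure at least $1/2$. By (\ref{heat}) it contains a point $y$ with $d(x,y)\leq CNR$.

Follow a minimal geodesic from $y$ to $x$ for as long as $w<\lambda$. This part of the geodesic lies in $U$. The balls of radius $200R$ along it lie in $B(x,KR)$, and $x\notin Z$. So $Q<\theta$ there, by Lemma \ref{detect}(2). By volume comparison $F$ changes by at most $C\log N$. The shape $\varphi$ changes by at most $C\delta^{1/2}NR\leq1$. Hence
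\[
w\leq\lambda/2+C\log N+1\leq3\lambda/4
\]
throughout. By continuity we reach $x$ with $w(x)<\lambda$, so $x\in U$.

Take $U_t=U^\circ$. By Proposition \ref{fibration} it is fibred by embedded, mutually homologous special Lagrangian tori. We have $\Vol M\geq c\ell^n$, and $\epsilon,\kappa,R$ are fixed powers of $K=e^{C_0\sqrt{\log\ell}}$. So (\ref{Evol}) gives
\[
\mu_t(X_t\setminus U_t)\leq\frac{\Vol E}{\Vol M}\leq\ell^{-2}e^{C\sqrt{\log\ell}} .
\]
The fibres have diameter less than $K^2$ in $M$. By (\ref{ontorus}), $|\Rm|\leq R^{-2}$ on $B(y,R)$ for all $y\in U$. Undoing the rescaling gives the remaining assertions.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Theorem \ref{sharp}]
Multiply lengths by $\ell$. Then $X_t$ is a Riemannian product $M\times A$, where $A$ is flat and the K3 surface $M$ has volume comparable to $\ell^2$. Let $|\Rm|$ attain its maximum $s_0^{-2}>0$ at $z\in M$.

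Cheeger and Tian \cite{CT} prove that on a Ricci-flat $4$-manifold, $\int_{B(z,s)}|\Rm|^2\leq\epsilon_1$ implies $|\Rm|(z)\leq Cs^{-2}$, with universal $\epsilon_1,C$. The energy of $B(z,Cs_0)$ therefore exceeds $\epsilon_1$ for a suitable $C$, and its volume is at least $\epsilon_1s_0^4$. By \cite{CGT}, $\mathrm{inj}(z)\geq4c_1s_0$ for a universal $c_1\in(0,1)$.

Take $\Lambda=1/c_1$. We claim that no point $y\in B(z,c_1)\times A$ is $\Lambda$-flat. Otherwise let $T$ and $s=\Lambda\max(\diam T,1)$ be as in the definition. The ball $B(y,s)$ meets $\{z\}\times A$, so $s\leq s_0$. Hence $s_0\geq1$ and $\diam T\leq c_1s_0$. Thus $T\subset B(z,2c_1s_0)\times A$. The holomorphic volume form is exact on this set, which is impossible as $T$ is closed and calibrated.

It remains to show $\Vol B(z,c_1)\geq K^{-C}$, where the exponent may now depend on all earlier choices. Apply our construction to $M$. Then $\Vol(M\setminus U)\leq K^C$, and $\Vol B(y,1)\geq K^{-C}$ for $y\in U$ by (\ref{ontorus}). Choose $y\in U$ with $d=d(z,y)\leq d(z,U)+1$. If $d\geq3$, then $B(z,d-1)$ misses $U$. Volume comparison for annuli around $z$ gives
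\[
K^{-C}\leq\Vol\big(B(z,d+1)\setminus B(z,d-1)\big)\leq\frac Cd\Vol B(z,d-1)\leq\frac{K^C}d .
\]
So $d\leq K^C$ in every case, and
\[
\Vol B(z,c_1)\geq c(d+1)^{-4}\Vol B(y,1)\geq K^{-C}.
\]
Dividing by $\Vol M$ finishes the proof.
\end{proof}

\section{Further directions}\label{further}

The following questions are not settled here.

\begin{itemize}
\item Can $e^{C\sqrt{\log\ell}}$ be replaced by a power of $\log\ell$? In the Ooguri-Vafa model \cite{GW}, the fibres next to a nodal fibre have diameter of order $\ell^{-1}\sqrt{\log\ell}$. This suggests that some loss is unavoidable for the $\Lambda$-flat region. Our loss comes mainly from applying Cauchy-Schwarz to (\ref{total}), so an improvement seems to need a decay rate for the dissipation.
\item Does the lower bound in Theorem \ref{sharp} hold whenever $c_2(X_t)\cdot L^{n-2}\neq0$, in particular for holonomy $SU(n)$ with $n\geq3$? One would have to show that the curvature energy cannot concentrate over a set of codimension greater than two in the base.
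\end{itemize}

\end{document}
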